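\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{enumerate}

\newcommand\Rbb{\mathbb{R}}
\newcommand\Cbb{\mathbb{C}}
\newcommand\Pbb{\mathbb{P}}
\newcommand\Qbb{\mathbb{Q}}
\newcommand\Mcal{\mathcal{M}}
\newcommand\Ncal{\mathcal{N}}
\newcommand\Bcal{\mathcal{B}}
\newcommand\Pscr{\mathscr{P}}
\newcommand\NS{\mathrm{NS}}
\newcommand\DC{\mathrm{DC}}
\newcommand\Ord{\mathrm{Ord}}
\newcommand{\Ult}{\operatorname{Ult}}
\newcommand{\Coll}{\operatorname{Coll}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\lh}{\operatorname{lh}}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\cat}{{}^\frown}

\newcounter{savedenum}
\newcommand{\saveenum}{\setcounter{savedenum}{\value{enumi}}}
\newcommand{\resumeenum}{\setcounter{enumi}{\value{savedenum}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}

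\title[Forcing Axioms and $\diamondsuit$]
{Forcing Axioms and Jensen's Diamond: A $\Pi_2$-maximal model}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove from large cardinals that there is a single model of $\mathrm{ZFC}+\diamondsuit$
which satisfies every $\Pi_2$-sentence about $(H(\omega_2),\in,\NS)$ that can be forced
together with $\diamondsuit$.
By work of Asper\'o, Larson, and Moore, this is false when $\diamondsuit$ is weakened
to the Continuum Hypothesis.
The model is a homogeneous forcing extension of $L(\Gamma^\infty,\Rbb)$, where $\Gamma^\infty$
is the collection of universally Baire sets.
The main tool is a universally Baire method for iterating a countable elementary submodel
of the universe $\omega_1$ times, which is obtained without any iterability hypothesis.
\end{abstract}
\maketitle

\section{Introduction}

Many questions about objects of cardinality $\aleph_1$ ask whether every object of one kind
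admits an object of another kind: whether every Aronszajn tree has a specializing function,
for instance.
Such assertions are $\Pi_2$-sentences in the structure $(H(\omega_2),\in,\NS)$,
where $\NS$ is the nonstationary ideal on $\omega_1$, and they are the typical consequences
of forcing axioms.
Woodin discovered that, in the presence of large cardinals, they never compete with each other.
A single model, the $\Pbb_{\max}$ extension of $L(\Rbb)$, satisfies every
$\Pi_2$-sentence which can be forced at all \cite{Pmax}.

In this model the continuum is $\aleph_2$.
Shelah and Zapletal \cite{ShZa} called a statement $\phi$ \emph{$\Pi_2$-compact} if, roughly,
there is a canonical model of $\phi$ which satisfies all the $\Pi_2$-sentences that can
individually be forced together with $\phi$.
They found many examples, again with continuum $\aleph_2$ in the canonical model,
and they and Woodin asked whether the Continuum Hypothesis (CH) is another.
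It is not.
Asper\'o, Larson, and Moore \cite{ALM} produced two $\Pi_2$-sentences,
each of which can be forced together with CH, whose conjunction implies
$2^{\aleph_0}=2^{\aleph_1}$.
Moore \cite{partII} went on to show that CH refutes the forcing axiom for
completely proper forcings.
These results leave no room for an optimal forcing axiom relative to CH,
and they suggest that $\Pi_2$-maximality may simply be unavailable when the continuum is $\aleph_1$.

We will show that it returns in full when CH is strengthened to $\diamondsuit$.
Let $\Gamma^\infty$ be the collection of universally Baire sets of reals and set
$\Mcal = L(\Gamma^\infty,\Rbb)$.
The role which the determinacy of $L(\Rbb)$ has in the theory of $\Pbb_{\max}$
will be played by the following statement.
\begin{itemize}
\item[(S)] Every set of reals in $\Mcal$ is universally Baire, and $\Theta$ is regular in $\Mcal$.
\end{itemize}
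Woodin has proved that if $\kappa$ is supercompact and there is a proper class of Woodin cardinals,
then $\Coll(\omega,2^{2^\kappa})$ forces (S);
see \cite[\S 3.4]{tower} for the first clause and \cite[\S 1]{MuSa} for both.
Let $\Cbb = \Rbb^{<\omega_1}$, ordered by extension, and let $g:\omega_1\to\Rbb$ be
$\Cbb$-generic over $\Mcal$.
Let $\Ncal$ be an extension of $\Mcal[g]$ by $\Coll(\omega_2,\Pscr(\omega_1))$.
The second forcing serves only to make the Axiom of Choice true.

\begin{thm} \label{main}
Assume \textup{(S)} and that there is a proper class of measurable Woodin cardinals.
Then $\Ncal$ satisfies $\mathrm{ZFC}+\diamondsuit$.
If $Z$ is universally Baire, $\psi$ is a $\Pi_2$-sentence, and some set forcing extension of $V$ satisfies
\[
\diamondsuit \quad\textrm{and}\quad (H(\omega_2),\in,\NS,Z)\models\psi,
\]
then $(H(\omega_2),\in,\NS,Z)^{\Ncal}\models\psi$.
\end{thm}

As usual, $Z$ is given its canonical interpretation in forcing extensions.

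\begin{cor} \label{compact}
Assume that there is a supercompact cardinal and a proper class of measurable Woodin cardinals.
Then some forcing extension has an inner model of $\mathrm{ZFC}+\diamondsuit$ which satisfies
every $\Pi_2$-sentence about $(H(\omega_2),\in,\NS)$ that can be forced over $V$
together with $\diamondsuit$.
\end{cor}

Thus $\diamondsuit$ is $\Pi_2$-compact, with $\Mcal$ in the place of $L(\Rbb)$,
and there is no analog for $\diamondsuit$ of the pair of sentences in \cite{ALM}.
No restriction is placed on the forcings which witness the consistency of the individual sentences;
they may add reals or collapse $\omega_1$.

The proof has two parts.
Given a forcing extension which satisfies $\diamondsuit$ and $\psi$, we stretch a countable copy of it
in $\omega_1$ steps so that it comes to contain every real.
Constructions of this kind underlie Woodin's $\Sigma^2_1$-Absoluteness Theorem and its refinements
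by Steel and others; see \cite{Farah} \cite{FKLM} \cite{KLZ} \cite{tower}.
In \cite{FKLM}, a $\diamondsuit$-sequence of the ambient universe is used to guide the construction.
Here the $\diamondsuit$-sequence belongs to the model being stretched, and it allows us to arrange
that the final model contains the generic object $g$.

This is useful only if the construction can be carried out inside of $\Mcal[g]$,
and that is the more difficult part.
Reals are absorbed by means of iteration trees, and the iteration is ordinarily kept well founded
by choosing embeddings of the iterates back into $V$.
These choices are not available in $\Mcal$.
The customary remedy is to assume that there are suitable models with universally Baire iteration strategies
(compare the discussion of $\Sigma^2_1$-absoluteness in $\Omega$-logic in \cite[\S 1]{beyond}).
Instead we prove what is needed (Theorem \ref{iteration}).
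The alternating chains of Martin and Steel \cite{PD} are used to replace an arbitrary embedding into $V$
by a canonical embedding into an iterate of $V$.
The descending ordinals on the odd branches of the chains are then used to show that
this iterate is locally an iterated ultrapower by measures.
It follows that it has an unambiguous opinion about which further steps are well founded.

Two things are not claimed.
Like the models of \cite{ShZa} and \cite{Pmax}, $\Ncal$ is a forcing extension of an inner model,
and we do not show that its $\Pi_2$-theory can be forced over $V$.
Also, we do not settle Steel's question (see \cite{KLZ} \cite{beyond}) of whether $\diamondsuit$ implies,
under large cardinals, every $\Sigma^2_2$-sentence which can be forced together with CH.
The bearing of Theorem \ref{main} on that question is noted at the end of the article.

We assume familiarity with extenders and with the stationary tower,
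for which \cite{Neeman} and \cite{tower} are suitable references.
No fine structure is used.

\section{Background on extenders and generic embeddings}

Reals are elements of $\omega^\omega$, and hereditarily countable sets are coded by reals
in the usual way.
A set of reals is \emph{${<}\Delta$-universally Baire} if for each poset in $V_\Delta$ it is the projection
of one of two trees which are forced to project to complements.
If $\Delta$ is large enough, every such set is universally Baire.
We will use the following criterion (see \cite[Lemma 4.1]{DMT}).

\begin{fact} \label{hulls}
Let $Z\subseteq\Rbb$, let $\phi$ be a formula, and let $\chi$ be inaccessible with $a,\Delta\in V_\chi$.
Suppose that whenever $\bar V$ is countable and transitive, $\sigma:\bar V\to V_\chi$ is elementary with
$\sigma(\bar a,\bar\Delta)=(a,\Delta)$, and $G$ is $\bar V$-generic for a poset of rank less than $\bar\Delta$,
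we have $Z\cap\bar V[G]=\{x : \bar V[G]\models\phi(x,\bar a)\}$.
Then $Z$ is ${<}\Delta$-universally Baire.
\end{fact}

For $\eta$ inaccessible, a \emph{$(\kappa,\eta)$-extender} is a system $E=\langle E_a : a\in V_\eta\rangle$, where
\[
E_a=\{B\subseteq V_\kappa : a\in i(B)\}
\]
for some elementary $i:V\to N$ with critical point $\kappa$
such that $\kappa<\eta\leq i(\kappa)$ and $V_\eta\subseteq N$.
If $E$ is an extender of $S$ and $R$ has the same $V_{\kappa+1}$ as $S$, then we can form
$i_E:R\to\Ult(R,E)$.
This ultrapower has the same $V_\eta$ as $S$, and for $B\subseteq V_\kappa$ the set $i_E(B)\cap V_\eta$
depends only on $B$ and $E$.
If $R$ and $S$ are closed under $\omega$-sequences, then $\Ult(R,E)$ is well founded
and closed under $\omega$-sequences.
If $T\subseteq V_\delta$, then $\kappa<\delta$ \emph{reflects $T$} if for each inaccessible $\eta\in(\kappa,\delta)$
there is a $(\kappa,\eta)$-extender $E$ with $i_E(T)\cap V_\eta=T\cap V_\eta$.
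When $\delta$ is Woodin, each $T\subseteq V_\delta$ is reflected by unboundedly many $\kappa<\delta$.

A \emph{tower} is a sequence $\vec\mu=\langle\mu_n : n<\omega\rangle$ of countably complete ultrafilters,
$\mu_n$ on $I^n$ for some set $I$, in which $\mu_{n+1}$ projects to $\mu_n$.
A \emph{fiber} through sets $A_n\in\mu_n$ is a $w\in I^\omega$ with $w\rest n\in A_n$ for all $n$.
The tower is \emph{well founded} if $\Ult(V,\vec\mu)$ is; this is equivalent to
there being a fiber through every such sequence of sets.
Otherwise it has a \emph{descent}: a sequence of functions $f_n:I^n\to\Ord$ such that
$f_{n+1}(u)<f_n(u\rest n)$ for $\mu_{n+1}$-almost all $u$.
We use freely that measures and extenders lift to extensions by posets smaller than their critical points.

An iteration tree is \emph{nice} if its extenders have strictly increasing inaccessible lengths
equal to their strengths.
Our trees have length $\omega$, and their extenders come from the images of some fixed
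rank initial segment of the base model.

\begin{fact}[Martin and Steel \cite{trees}] \label{branch}
A nice iteration tree of length $\omega$ on $V$ has a cofinal well founded branch.
\end{fact}

\begin{fact}[Neeman; see {\cite[\S 7]{Neeman}}] \label{genericity}
Let $M$ be a countable transitive model of ZFC, let $\delta$ be Woodin in $M$,
and let $G$ be $M$-generic for a poset of rank less than $\lambda<\delta$.
For every real $x$ there is a nice iteration tree of length $\omega$ on $M$, based on $V_\delta^M$
and with critical points above $\lambda$, such that for each cofinal well founded branch $b$,
$x$ is in a $\Coll(\omega,i_b(\delta))$-generic extension of $M_b[G]$.
\end{fact}

\begin{fact}[Bukovsk\'y \cite{Bukovsky}] \label{cover}
Let $N$ be an inner model of $W$, both satisfying ZFC, and let $\rho$ be an infinite cardinal of $N$.
Suppose that for each $f:\gamma\to\Ord$ in $W$ there is an $F\in N$ such that
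$f(\beta)\in F(\beta)$ and $|F(\beta)|^N\leq\rho$ for all $\beta<\gamma$.
Then $W$ is a $\rho^+$-c.c.\ forcing extension of $N$.
\end{fact}

Consider an iterated ultrapower $\langle N_\xi,j_{\xi\xi'} : \xi\leq\xi'\leq\zeta\rangle$ of $N_0=V$,
where $\zeta$ is countable, $N_{\xi+1}=\Ult(N_\xi,U_\xi)$, and in $N_\xi$, $\kappa_\xi$ is measurable and
$U_\xi$ is a nonprincipal $\kappa_\xi$-complete ultrafilter on $V_{\kappa_\xi}$.
All of its models are well founded.
The \emph{seed} $a_\xi$ is the element of $N_{\xi+1}$ represented by the identity.
We will always have that the $\kappa_\xi$ increase and that $a_\xi$ has rank less than $\kappa_{\xi+1}$.
Each element of $N_\xi$ has the form $j_{0\xi}(f)(u)$ for a finite tuple $u$ of seeds.
Since $N_\xi$ contains every real and $j_{0\xi}$ can be applied to an $\omega$-sequence of functions,
any forcing extension of $N_\xi$ which contains $\vec a\rest\xi$ contains every $\omega$-sequence of elements of $N_\xi$.
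Say that a set is \emph{generic over $N$ for $\Pbb$} if it belongs to a $\Pbb$-generic extension of $N$.
The next lemma is in the spirit of the analysis of iterated ultrapowers by Bukovsk\'y and Dehornoy
(see \cite{Dehornoy}).

\begin{lem} \label{seeds}
Suppose that $\zeta$ is a limit and that for cofinally many $\xi<\zeta$,
$\vec a\rest\xi$ is generic over $N_\xi$ for a poset of size less than $\kappa_\xi$.
Then $\vec a$ is generic over $N_\zeta$ for a poset of size at most $2^\rho$ in $N_\zeta$,
where $\rho=\sup_{\xi<\zeta}\kappa_\xi$.
\end{lem}

\begin{proof}
Both the hypothesis and the conclusion concern a rank initial segment of the universe,
so we may assume that $V=L[p]$ for a set of ordinals $p$.
Since $|V_\rho|=\rho$ in $N_\zeta$, the sequence $\vec a$ is coded over $N_\zeta$ by a subset of $\rho$.
Let $W=L[j_{0\zeta}(p)][\vec a]$ and let $f:\gamma\to\Ord$ be in $W$.

Let $\xi$ be as in the hypothesis.
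The part of the iteration after $\xi$ is determined by a countable sequence of elements of $N_\xi$.
Hence $j_{\xi\zeta}$ and $W$ are definable in $N_\xi[\vec a\rest\xi]$, and this model contains the
partial function $j_{\xi\zeta}^{-1}\circ f\circ j_{\xi\zeta}$.
Cover this function by an $F_\xi\in N_\xi$ whose values have size bounded below $\kappa_\xi$.
The values of $j_{\xi\zeta}(F_\xi)$ then have size less than $\rho$, and
$f(\beta)\in j_{\xi\zeta}(F_\xi)(\beta)$ whenever $\beta$ and $f(\beta)$ are in the range of $j_{\xi\zeta}$.
For each $\beta$, this happens for all large enough $\xi$.

List the functions $j_{\xi\zeta}(F_\xi)$ as $j_{0\zeta}(h_n)(u_n)$ $(n<\omega)$ with $u_n\in V_\rho$.
In $N_\zeta$, let $F(\beta)$ be the union of those sets $j_{0\zeta}(h_n)(u)(\beta)$, for $n<\omega$ and $u\in V_\rho$,
which are defined and have size at most $\rho$.
Then $F$ is as in Fact \ref{cover}, so $W$ is a $\rho^+$-c.c.\ extension of $N_\zeta$.
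The complete subalgebra which adds $\vec a$ has $\rho$ generators and therefore has size at most $2^\rho$.
\end{proof}

Finally, let $\kappa$ be Woodin.
The countable stationary tower $\Qbb_{<\kappa}$ consists of the stationary sets $b\in V_\kappa$ of countable
subsets of $\bigcup b$.
A generic filter $G$ gives an elementary embedding $j_G:V\to\Ult(V,G)$ into a transitive class,
with $j_G(\omega_1)=\kappa$.
Moreover $b\in G$ if and only if $j_G[\bigcup b]\in j_G(b)$,
and a function $f$ with domain $b\in G$ represents $[f]_G=j_G(f)(j_G[\bigcup b])$.
If $G\subseteq G'$, where $G'$ is generic for the tower at a larger Woodin cardinal, then
$[f]_G\mapsto[f]_{G'}$ is elementary and has critical point $\kappa$.
Proofs can be found in \cite{tower}.

\section{The construction} \label{construction}

In this section $\Delta$ is a limit of Woodin cardinals which carries a $(\Delta,\eta)$-extender $E$,
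where $\eta$ is the least inaccessible above $\Delta$.
There are unboundedly many such $\Delta$ below any measurable Woodin cardinal.
We assume that there is a proper class of inaccessibles.
Fix an inaccessible $\theta>\eta$, a countable transitive $M_0$, and an elementary
$\pi_0:M_0\to V_\theta$ with $\Delta$ in its range.
When a model $R$ comes with an embedding from $V$ or $M_0$, we write $x^R$ for the
object of $R$ which corresponds to $x$, and we omit the superscript when working inside of $R$.

A \emph{step} on an iterate $M$ of $M_0$ consists of an elementary $k:M\to M'$ with $M'$ transitive,
a set $I\in M$, and a sequence $s\in k(I)^\omega$ such that:
\begin{itemize}
\item every element of $M'$ is $k(f)(s\rest n)$ for some $f\in M$ and $n<\omega$;
\item each $\mu_n=\{B\in\Pscr(I^n)^M : s\rest n\in k(B)\}$ belongs to $M$ and is $\Delta^+$-complete there.
\end{itemize}
We call $\vec\mu$ the tower of the step.
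An ultrapower by a $\Delta^+$-complete ultrafilter of $M$ is a step, with $s$ constant.
So is the embedding along a cofinal well founded branch of a nice tree with critical points above $\Delta$:
take $I$ to be a rank initial segment on which the tree is based and let $s$ enumerate $k(I)$.
Here $\mu_n\in M$ because it is derived from a finite part of the tree.
A \emph{stack} is a countable sequence of steps $M_\alpha\to M_{\alpha+1}$ $(\alpha<\zeta)$,
with direct limits taken at limit ordinals; $M_\zeta$ is its \emph{last model}.
Our goal is to single out a universally Baire collection of stacks.

Fix a well ordering of $V_\theta$, which will be used to make choices.
Fix also limit ordinals $c_0<c_1$ above $\theta$ such that $V_{c_0}$ and $V_{c_1}$
satisfy the same formulas with parameters in $V_{\theta+1}$.
We define a continuous increasing chain $D_\gamma$ $(\gamma<\Delta)$ of elementary submodels of $V_\theta$,
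each of size less than $\Delta$, starting with the range of $\pi_0$.
Given $D_\gamma$, let $e_\gamma$ be a bijection from $|D_\gamma|$ onto $D_\gamma$,
let $\nu_\gamma$ be the least inaccessible above $\gamma$ and $|D_\gamma|$, and
let $\delta_\gamma$ be the least Woodin cardinal above $\nu_\gamma$.
For $\beta>\theta$ and a finite sequence $v$ from $V_\theta$, set
\[
T_\gamma(\beta,v)=\{(\phi,u)\in V_{\delta_\gamma} : V_\beta\models\phi(u,v,e_\gamma,\delta_\gamma,\theta)\}.
\]
Choose $D_{\gamma+1}$ so that for each finite sequence $v$ from $D_{\gamma+1}$ and each $y\in V_\theta$ there is a
$y'\in D_{\gamma+1}$ with $T_\gamma(c_0,v\cat y')=T_\gamma(c_0,v\cat y)$.
This is possible since $2^{\delta_\gamma}<\Delta$.
Let $D=\bigcup_{\gamma<\Delta}D_\gamma$.

The following lemma is a version of the alternating chain construction of \cite{PD}.
We include the proof since its details are needed later.
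The subscript $\gamma$ is dropped from $e$, $\nu$, $\delta$, and $T$.

\begin{lem} \label{chain}
Let $\gamma<\Delta$ and $w\in(V_\theta)^\omega$.
There are embeddings $i_n:V\to R_n$ and $i'_n:V\to S_n$ and further objects, for $n<\omega$, such that:
\begin{enumerate}

\item \label{models}
$R_0=S_0=V$; $R_{n+1}=\Ult(R_n,E_n)$ for a $(\kappa_n,\eta_n)$-extender $E_n$ of $S_n$; and
$S_{n+1}=\Ult(S_n,F_n)$ for a $(\kappa'_n,\lambda_{n+1})$-extender $F_n$ of $R_{n+1}$;

\item \label{order}
$\nu<\kappa_n<\lambda_n<\kappa'_n<\eta_n<\kappa_{n+1}<\delta$, $\lambda_n$ is inaccessible in $R_n$, and
$R_n$ and $S_n$ have the same $V_{\lambda_n}$;

\item \label{nodes}
$v_n\in i_n(D_{\gamma+1})^n$ and $v_{n+1}$ extends $i_{E_n}(v_n)$;

\item \label{types}
$\beta_n$ is a limit ordinal above $\theta$ and, writing $w_n=i'_n(w\rest n)$,
$\kappa_n$ reflects $T(\beta_n+1,w_n)$ in $S_n$ and
\[
T^{R_n}(c_0+1,v_n)\cap V_{\kappa_n}=T^{S_n}(\beta_n+1,w_n)\cap V_{\kappa_n};
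\]

\item \label{descent}
$\beta_{n+1}$ is the least ordinal which satisfies \textup{(\ref{types})} at $n+1$, and $\beta_{n+1}<i_{F_n}(\beta_n)$.

\saveenum
\end{enumerate}
The construction up to $R_n$, $S_n$, $v_n$, and $\beta_n$ is uniformly defined from $\gamma$ and $w\rest n$.
\end{lem}

\begin{proof}
All of the embeddings fix the inaccessibles $\delta$ and $\theta$.
We always make the least possible choice.
Let $\beta_0=c_0$, let $\kappa_0>\nu$ reflect $T(c_0+1,\emptyset)$, and let $\lambda_0$ be the next inaccessible.

Given stage $n$, work in $S_n$ and put $w'=i'_n(w\rest n+1)$.
Let $\kappa'_n>\lambda_n$ reflect $T(\beta_n,w')$, let $\eta_n$ be the next inaccessible,
and let $E_n$ be a $(\kappa_n,\eta_n)$-extender witnessing the reflection in (\ref{types}).
Then
\[
T^{R_{n+1}}(c_0+1,i_{E_n}(v_n))\cap V_{\eta_n}=T^{S_n}(\beta_n+1,w_n)\cap V_{\eta_n}.
\]
Let $u=T^{S_n}(\beta_n,w')\cap V_{\kappa'_n}$.
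The right hand side records that for some $y\in V_\theta$, if $\beta$ is the largest ordinal,
then $\kappa'_n$ reflects $T(\beta,w_n\cat y)$ and $T(\beta,w_n\cat y)\cap V_{\kappa'_n}=u$.
Hence in $R_{n+1}$ there is a one point extension $v_{n+1}$ of $i_{E_n}(v_n)$ such that
$\kappa'_n$ reflects $T(c_0,v_{n+1})$ and $T(c_0,v_{n+1})\cap V_{\kappa'_n}=u$.
We may take it to satisfy (\ref{nodes}).

Now work in $R_{n+1}$, where $T(c_0,v_{n+1})=T(c_1,v_{n+1})$.
Let $\kappa_{n+1}>\eta_n$ reflect $T(c_0+1,v_{n+1})$, let $\lambda_{n+1}$ be the next inaccessible,
and let $F_n$ be a $(\kappa'_n,\lambda_{n+1})$-extender witnessing that $\kappa'_n$ reflects $T(c_1,v_{n+1})$.
Then
\[
T^{S_{n+1}}(i_{F_n}(\beta_n),w_{n+1})\cap V_{\lambda_{n+1}}=T^{R_{n+1}}(c_1,v_{n+1})\cap V_{\lambda_{n+1}}.
\]
Let $u'=T^{R_{n+1}}(c_0+1,v_{n+1})\cap V_{\kappa_{n+1}}$.
The right hand side records that for some limit $\beta>\theta$, $\kappa_{n+1}$ reflects $T(\beta+1,v_{n+1})$
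and $T(\beta+1,v_{n+1})\cap V_{\kappa_{n+1}}=u'$.
So in $S_{n+1}$ there is such a $\beta<i_{F_n}(\beta_n)$ for $w_{n+1}$.
Let $\beta_{n+1}$ be the least one.
\end{proof}

Each $B\in D_\gamma$ is $e(\xi)$ for some $\xi<\nu$, so (\ref{types}) gives
\begin{equation}\tag{$*$}\label{transfer}
v_n\in i_n(B)\iff w\rest n\in B \qquad (B\in D_\gamma).
\end{equation}
Call $\langle E_0,\ldots,E_{n-1},v_n\rangle$ the \emph{even part} of the chain for $\gamma$ and $w\rest n$.
There are only $\Delta$ possible even parts.
For each $\Delta^+$-complete ultrafilter $\mu\in D$ on a set of the form $I^n$, fix $A_\mu\in\mu$ so that:
\begin{enumerate}
\resumeenum

\item \label{small}
$A_\mu\subseteq B$ for all $B\in\mu\cap D$;

\item \label{constant}
for each $\gamma<\Delta$, all elements of $A_\mu$ give rise to the same even part;

\item \label{test}
in any extension by a poset of size at most $2^\Delta$, a tower $\vec\mu$ of such ultrafilters
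is well founded if and only if there is a fiber through $\langle A_{\mu_n} : n<\omega\rangle$.

\saveenum
\end{enumerate}
To obtain (\ref{test}), choose for each poset on $2^\Delta$ and each nice name for an ill founded tower
a name for a descent consisting of functions in $V$.
Require $A_\mu$ to be contained in each set in $\mu$ which is a possible value of some
$\{u : f_{n+1}(u)<f_n(u\rest n)\}$.
The number of these sets is smaller than any measurable cardinal above $\Delta$.

We now define by recursion what it means for a stack to be \emph{approved}.
The definition is made for stacks in $V[G]$, where $G$ is generic for a (possibly trivial) poset in $V_\Delta$.
Together with an approved stack of length $\zeta$ we define a directed system
$j_{\alpha\alpha'}:P_\alpha\to P_{\alpha'}$ $(\alpha\leq\alpha'\leq\zeta)$ with $P_0=V$, and elementary maps
$\pi_\alpha:M_\alpha\to V_\theta^{P_\alpha}$ which have range contained in $D^{P_\alpha}$
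and which commute with the two systems.
At limits we take direct limits and impose no requirement;
Lemma \ref{local} will show that they are well founded.

Suppose that $P_\alpha$ and $\pi_\alpha$ are given and that the next step is $(k,I,s)$, with tower $\vec\mu$.
The step is \emph{approved} if there is a fiber $w\in V[G]$ through
\[
\langle A^{P_\alpha}_{\pi_\alpha(\mu_n)} : n<\omega\rangle .
\]
In this case let $i:P_\alpha\to R_0$ be the ultrapower by $E^{P_\alpha}$, and let $\gamma=\Delta^{P_\alpha}$ be its
critical point.
Observe that $i[D^{P_\alpha}]\subseteq D^{R_0}_\gamma$.
Carry out the construction of Lemma \ref{chain} in $R_0$ for $\gamma$ and each $i(w\rest n)$.
This gives an infinite chain, which need not belong to $R_0$.
Let $P_{\alpha+1}$ be the direct limit of the $R_n$, let $v$ be the union of the images of the $v_n$ in $P_{\alpha+1}$,
and set
\[
\pi_{\alpha+1}(k(f)(s\rest n))=j_{\alpha,\alpha+1}(\pi_\alpha(f))(v\rest n).
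\]
By (\ref{transfer}) and (\ref{small}), $B\in\mu_n$ if and only if $v\rest n\in j_{\alpha,\alpha+1}(\pi_\alpha(B))$.
Thus $\pi_{\alpha+1}$ is well defined and elementary, and by (\ref{nodes}) its range is contained in $D^{P_{\alpha+1}}$.
By (\ref{constant}), the embedding $P_\alpha\to R_n$ and the sequence $v_n$ are uniformly definable in $P_\alpha$
from $\pi_\alpha(\mu_n)$ and the images of our fixed parameters.
In particular $P_{\alpha+1}$ and $\pi_{\alpha+1}$ do not depend on $w$.

The next lemma is the heart of the matter.
We would like to replace each $E_n$ by one of its measures, but that measure must lie in the hull generated
by the earlier seeds, which looks like an infinite regress.
The regress is resolved by letting each seed record a theory of an odd model,
from which the next measure can be computed.
Condition (\ref{descent}) provides the room to do so.
The use of descending ordinals to pay for hulls goes back to the well foundedness proofs in \cite{PD} and \cite{trees}.

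\begin{lem} \label{local}
Suppose that a stack of length $\zeta$ in $V[G]$ is approved.
Every countable subset of $P_\zeta$ in $V[G]$ is contained in a well founded $K\prec P_\zeta$
such that $j_{0\zeta}[V]\subseteq K$ and the transitive collapse $\bar K$ has a forcing extension, by a poset of size at most
$(2^\Delta)^{\bar K}$, which contains every $\omega$-sequence of elements of $\bar K$ in $V[G]$.
In particular $P_\zeta$ is well founded.
\end{lem}

\begin{proof}
By induction we may assume that $P_\alpha$ is well founded for $\alpha<\zeta$.
Fix a fiber for each step, and hence the odd models of each chain.
Let $\chi$ be a large inaccessible and let $X$ be a countable elementary submodel of $(V_\chi[G],\in,V_\chi)$
which contains all of these data and the given countable set.
Since $G$ is small, there is a function $C\in V$, whose domain is some $\epsilon<\Delta$, with $X\cap V$ contained in its range.
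For $\xi<\epsilon$ and $u\in V_\Delta$, let $\Psi(\xi,u)=C(\xi)(u)$ if this is defined and in $V_\theta$,
and let it be $0$ otherwise.
Suppose that $R$ is any of the models $P_\alpha$, $R_n$, or $S_n$, and that $R$ is generated over the image of $V$
by $V_\rho^R$, where $\rho\leq\Delta^R$.
By the elementarity of $X$,
\begin{equation}\tag{$**$}\label{naming}
X\cap V_\theta^R\subseteq\{\Psi^R(\xi,u) : \xi<\epsilon,\ u\in X\cap V_\rho^R\}.
\end{equation}
We may take $\rho=\Delta^{P_\alpha}$ for $P_\alpha$, $\rho=\lambda_n$ for $S_n$, and
$\rho=\rho_n<\kappa_n$ for $R_n$, where $\rho_0=\nu$ and $\rho_{n+1}=\eta_n$.

List the models $P_\alpha$, and the models $R_n$ of each chain, in their natural order.
For each model $R$ on this list we will define $K\prec R$, containing the image of $V$, such that $X\cap R\subseteq K$.
Begin with $K=V$ and take direct limits at limits.
If the model after $R$ is $R'=\Ult(R,F)$, then we will choose an $a$ such that $F_a\in K$ and let
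\[
K'=\{i_F(f)(a) : f\in K\}\prec R'.
\]
The collapse of $K'$ is the ultrapower of $\bar K$ by the collapse of $F_a$.
So the models $\bar K$ form an iterated ultrapower as in the discussion before Lemma \ref{seeds},
and they are well founded.
To see that $X\cap R'\subseteq K'$, it will be enough to check that $K'$ contains each element of $X$ which is in the
index set of $F$.
We will also maintain that $G$ and the sequence of earlier seeds are generic over $\bar K$,
for a poset whose size is at most $(2^\Delta)^{\bar K}$ when $R=P_\alpha$ and is less than the collapse of $\nu$ when $R=R_n$.
For $\alpha>0$, $P_\alpha$ occupies a limit position on the list, and there this follows from Lemma \ref{seeds} applied in $V[G]$.
As we have seen, it gives the conclusion of the lemma.
It remains to choose $a$ in two cases.

\smallskip
\emph{Case 1: $R=P_\alpha$ and $F=E^R$.}
Work in $R$.
For $\xi<\epsilon$ and $u\in V_\Delta$, let $h(\xi,u)$ be $\Psi(\xi,u)$ if this is in $V_\eta$, and $0$ otherwise.
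Let $B\in K$ be a subset of $V_{\Delta+1}$ whose collapse $\bar B$ codes the poset given by the inductive hypothesis,
together with names for $G$ and the earlier seeds.
Set $a=(h,B)$.
Then $a\in K\cap V_\eta$ and so $F_a\in K$.
By (\ref{naming}), each element of $X\cap V_\eta$ is $h(\xi,u)$ for some $\xi$ and $u$ which are in $K$ and fixed by $i_F$;
it is therefore in $K'$.
The factor map from $\bar K'$ into $\Ult(\bar K,\bar F)$ is the identity on $V^{\bar K}_{\Delta+1}$,
and so the second coordinate of the new seed is $\bar B$ itself.
Thus $\bar B\in\bar K'\subseteq\bar K$, and the same poset witnesses the genericity requirement for $K'$.
It will continue to do so for each $R_n$, since the critical points $\kappa_n$ are above $\nu$.

\smallskip
\emph{Case 2: $R=R_n$ and $F=E_n$.}
For $\xi,\xi'<\epsilon$ and $u\in V^{R_n}_{\rho_n}$ define
\[
h(\xi,u)=\Psi^{R_n}(\xi,u),\qquad h'(\xi',\xi,u)=\Psi^{S_n}(\xi',h(\xi,u)),
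\]
where a value of $h$ is replaced by $0$ if it is not in $V_{\lambda_n}$ and a value of $h'$ is replaced by $0$ if it is not in $V_{\eta_n}$.
Then $h\in K\cap V_{\lambda_n}$, so that $h\in S_n$ and $h'\in V^{S_n}_{\eta_n}$.
In $S_n$, let
\[
\tau_n=\{(\phi,u)\in V_{\kappa'_n} : V_{\beta_n}\models\phi(u,\Psi,\theta)\}
\]
and set $a=(h',\tau_n)$.
By (\ref{naming}), applied first to $S_n$ and then to $R_n$, each element of $X\cap V^{S_n}_{\eta_n}$
is $h'(\xi',\xi,u)$ for some $u\in X\cap V^{R_n}_{\rho_n}$.
These arguments are in $K$ and are fixed by $i_F$, so the value is in $K'$.

We must show that $F_a\in K$.
If $n=0$, then $S_0=R_0$ and $F_a$ is definable in $R_0$ from elements of $K$.
Suppose that $n>0$ and let $\beta=i_{F_{n-1}}(\beta_{n-1})$.
The set
\[
\tau=i_{F_{n-1}}(\tau_{n-1})\cap V_{\lambda_n}
\]
is computed in $R_n$ from $F_{n-1}$, which is in $X\cap R_n$, and $\tau_{n-1}$, which is a coordinate of the previous seed.
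Hence $\tau\in K$.
By elementarity, $\tau$ is the theory of $V^{S_n}_\beta$ with parameters $\Psi^{S_n}$, $\theta$, and the elements of $V_{\lambda_n}$.

Call a set \emph{named} if it is definable in $V_\beta^{S_n}$ from $\Psi^{S_n}$, $\theta$, and elements of $K\cap V_{\lambda_n}$.
By (\ref{naming}) every element of $X\cap V^{S_n}_\theta$ is named.
This includes $E_n$, $\kappa_n$, $\kappa'_n$, $\eta_n$, $w_n$, $e^{S_n}$, $\delta$, and $T^{R_n}(c_0+1,v_n)\cap V_{\kappa_n}$.
By (\ref{descent}), $\beta_n$ is less than the limit ordinal $\beta$ and is named.
Hence $\tau_n$ is named.
Since $h$ is named, so are $h'$, $a$, and $F_a$.
Now $F_a\in V_{\lambda_n}$, so there are a formula $\phi$ and a $u\in K$ such that $F_a$ is the unique $U$ with
$(\phi,(u,U))\in\tau$.
Therefore $F_a\in K$.
\end{proof}

\begin{lem} \label{dichotomy}
Suppose that a stack of length $\alpha$ in $V[G]$ is approved.
\begin{enumerate}[(a)]
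\item A step on $M_\alpha$ with tower $\vec\mu$ fails to be approved if and only if
$\langle\pi_\alpha(\mu_n) : n<\omega\rangle$ has a descent whose terms are in $V_\theta^{P_\alpha}$.
\item The ultrapower by any $\Delta^+$-complete ultrafilter of $M_\alpha$ is approved.
\item Each nice tree of length $\omega$ on $M_\alpha$ with critical points above $\Delta$ has a cofinal well founded branch
which gives an approved step.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K$ be given by Lemma \ref{local} for a countable set which contains the range of $\pi_\alpha$.
In proving (a), include also the terms of a fiber and of a descent, whichever of these exist.
Let $W$ be the forcing extension of $\bar K$ given by the lemma, and let $\bar\pi$ be $\pi_\alpha$ followed by the collapse.
Then $W$ contains $\bar\pi$, all the reals, and the collapses of those sequences.
By (\ref{test}) in $\bar K$, the $\bar\pi$-image of the tower of a step has in $W$ either a fiber through
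the sets $A_\mu^{\bar K}$ or a descent with terms in $V_\theta^{\bar K}$, but not both.
Either one is carried to $P_\alpha$ by the inverse of the collapse.
This proves (a), and it shows that a step is approved if the $\bar\pi$-image of its tower is well founded.
That is clearly so in (b).

For (c), use $\bar\pi$ to copy the tree to $\bar K$.
The copy belongs to $W$, and it lifts to a nice tree on $W$ because its critical points are above $(2^\Delta)^{\bar K}$.
By Fact \ref{branch} in $W$ it has a cofinal well founded branch $b$.
Both the limit along $b$ of the original tree and the ultrapower of $\bar K$ by the $\bar\pi$-image of the resulting tower
embed into the limit along $b$ of the copy.
\end{proof}

\begin{thm} \label{iteration}
The set of codes for approved stacks on $M_0$ is ${<}\Delta$-universally Baire.
The union of a countable chain of approved stacks is approved, and every approved stack can be extended as in
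\textup{(b)} and \textup{(c)} of Lemma \ref{dichotomy}.
If $k:M_0\to M$ is the embedding into the last model of an approved stack, then there is an elementary
$\pi:M\to V_\theta$ with $\pi\circ k=\pi_0$.
\end{thm}

\begin{proof}
The second sentence has already been established.
For the third, we have $\pi_\zeta\circ k=j_{0\zeta}(\pi_0)$.
Since $P_\zeta$ is well founded and $M$ and $k$ are countable in it, absoluteness gives a map in $P_\zeta$
with this property of $\pi_\zeta$.
Now use the elementarity of $j_{0\zeta}$.

For the first sentence we apply Fact \ref{hulls}.
Approval can be computed from any inaccessible rank initial segment of $V$ which contains our fixed parameters,
so it is expressed by a formula with a set parameter.
Let $\sigma:\bar V\to V_\chi$ and $G$ be as in Fact \ref{hulls}, and consider a stack coded in $\bar V[G]$.
Suppose that its first $\alpha$ steps are approved both in $\bar V[G]$ and in $V$, with associated objects
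$\bar P_\alpha,\bar\pi_\alpha$ and $P_\alpha,\pi_\alpha$.
We claim that there is an elementary $\sigma_\alpha:\bar P_\alpha\to V_\chi^{P_\alpha}$ such that
$\sigma_\alpha\circ\bar\pi_\alpha=\pi_\alpha$, where $\sigma_0=\sigma$ and the $\sigma_\alpha$ commute with the two directed systems.
At limits this is clear.
At a successor $\alpha+1$, the embedding $\bar P_\alpha\to\bar R_n$ and the sequence $\bar v_n$ are defined from $\bar\pi_\alpha(\mu_n)$
in the same way as $P_\alpha\to R_n$ and $v_n$ are defined from $\pi_\alpha(\mu_n)$.
So $\sigma_\alpha$ restricts to commuting elementary maps $\bar R_n\to V_\chi^{R_n}$ which send $\bar v_n$ to $v_n$,
and their limit is $\sigma_{\alpha+1}$.

Now if the next step is approved in $\bar V[G]$, then $\sigma_\alpha$ carries a fiber to a fiber, and the step is approved in $V$.
If it is not, then Lemma \ref{dichotomy}(a) in $\bar V[G]$ gives a descent, which $\sigma_\alpha$ carries to a descent.
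By Lemma \ref{dichotomy}(a) in $V$, the step is not approved in $V$.
Hence $\bar V[G]$ and $V$ agree about whether the stack is approved.
\end{proof}

\section{The model}

The first two lemmas of this section will be applied inside of countable models.
They are the only place where the hypothesis that $\psi$ is consistent with $\diamondsuit$,
and not merely with CH, is used.
The first is a form of the generic Laver diamond of Viale (see \cite{Cox}).
If $X$ is a countable elementary submodel, then generic filters over $X$ and the values of names in $X$
are understood by way of the transitive collapse of $X$.

\begin{lem} \label{guess}
Assume $\diamondsuit$ and let $p_0\in\Cbb$.
There is a $d:\omega_1\to\Rbb$ extending $p_0$ with the following property.
If $\dot p$ is a $\Pbb$-name for an element of $\Cbb$, $\chi$ is a large regular cardinal, and $z\in H(\chi)$,
then there are a countable $Y\prec H(\chi)$ containing $\Pbb$, $\dot p$, and $z$, and a $Y$-generic $h$, such that
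$(d\rest\alpha)\cat\dot p^h\subseteq d$, where $\alpha=Y\cap\omega_1$.
\end{lem}

\begin{proof}
Build $d$ by concatenating nonempty countable blocks, starting with $p_0$.
Suppose that a block is to begin at $\alpha$.
If the $\alpha$th term of the $\diamondsuit$-sequence codes a countable transitive model with a distinguished poset
and a distinguished name for an element of $\Cbb$, then choose a generic filter over this model and let the block begin with the value of the name.
Blocks begin at a club of ordinals.
Given $\Pbb$, $\dot p$, and $z$, take a continuous chain $Y_\alpha$ $(\alpha<\omega_1)$ of countable elementary submodels which contain them,
with $\alpha\subseteq Y_\alpha$, and code its union by a subset of $\omega_1$.
There is an $\alpha=Y_\alpha\cap\omega_1$ at which a block begins and $(Y_\alpha,\in,\Pbb,\dot p)$ is guessed.
\end{proof}

\begin{lem} \label{steer}
Let $d$ be as in Lemma \ref{guess}, let $\kappa<\lambda<\kappa'$ with $\kappa$ and $\kappa'$ Woodin,
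and let $G\times h$ be generic for $\Qbb_{<\kappa}\times\Coll(\omega,\lambda)$.
In any extension of $V[G][h]$ in which $V_{\kappa'+1}$ is countable, the following hold.
\begin{enumerate}[(a)]
\item For each $p\in\Cbb^{V[G][h]}$ there is a $V$-generic $G'\subseteq\Qbb_{<\kappa'}$ containing $G$ such that
$j_G(d)\cat p\subseteq j_{G'}(d)$.
\item If $[f]_G$ is a stationary subset of $\omega_1$ in $\Ult(V,G)$, then there is a $V$-generic
$G'\subseteq\Qbb_{<\kappa'}$ containing $G$ such that $\kappa\in[f]_{G'}$.
\end{enumerate}
\end{lem}

\begin{proof}
The existence of $G'$ is $\Sigma^1_1$ in a code for $V_{\kappa'+1}$ and the other data, so it does not depend on the extension.
It is enough to show, for a given condition $(b,r)$ and a given name $\dot p$ or function $f$, that there is
some generic $G\times h$ containing $(b,r)$ for which $G'$ exists.
In (b) we may assume that $f$ has domain $b$ and that all of its values are stationary.
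Fix an inaccessible $\gamma$ between $\lambda$ and $\kappa'$; we may assume that $\dot p\in V_\gamma$.
For a countable $X\prec V_\gamma$ containing the relevant parameters, let
\[
G_X=\{c\in X\cap\Qbb_{<\kappa} : X\cap\textstyle\bigcup c\in c\},\qquad \alpha_X=\otp(X\cap\kappa).
\]

Let $F:(V_\gamma)^{<\omega}\to V_\gamma$.
We claim that $\Pbb=\Coll(\omega,V_\gamma)$ adds an $X\prec V_\gamma$, containing the parameters and closed under $F$, such that
$G_X$ is $X$-generic, $b\in G_X$, and $\alpha_X=\omega_1^V$.
Indeed, if $G$ is generic and contains $b$, then $j_G[V_\gamma]$ has these properties relative to $\Ult(V,G)$ and the images of the parameters.
By $\Sigma^1_1$-absoluteness, $j_G(\Pbb)$ adds such a set over $\Ult(V,G)$, and the claim follows by elementarity.
Let $\dot X$ name such a set.

Suppose that $Y\prec H(\chi)$ is countable and contains all of this, that $\sigma:\bar Y\to Y$ inverts the collapse,
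and that $\bar X$ is the value of $\dot X$ under a $Y$-generic filter.
Then $X=\sigma[\bar X]$ is in $V$, is elementary in $V_\gamma$, and is closed under $F$, and $\alpha_X=Y\cap\omega_1$.
For each condition $c\in\bar X$ of the tower, genericity implies that $\bar X\cap\bigcup c$ belongs to $\bar Y$ and is countable there.
Its image under $\sigma$ is therefore $X\cap\bigcup\sigma(c)$.
It follows that $G_X=\sigma[G_{\bar X}]$, so $G_X$ is $X$-generic and contains $b$.

For (a), let $\dot h$ name a filter such that $G_{\dot X}\times\dot h$ is $\dot X$-generic and contains $(b,r)$.
Apply Lemma \ref{guess} to the $\Pbb$-name for the value of $\dot p$ under this product.
The resulting $X$ belongs to the set $\Bcal$ of all countable $X\prec V_\gamma$ such that for some $h$,
$G_X\times h$ is $X$-generic, contains $(b,r)$, and
\[
(d\rest\alpha_X)\cat\dot p^{\,G_X\times h}\subseteq d.
\]
Since $F$ was arbitrary, $\Bcal$ is stationary.
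Let $G'\subseteq\Qbb_{<\kappa'}$ be generic with $\Bcal\in G'$, so that $j_{G'}[V_\gamma]\in j_{G'}(\Bcal)$.
This means that for $G=G'\cap V_\kappa$ and some $h$, $G\times h$ is $V$-generic, contains $(b,r)$, and
$(j_{G'}(d)\rest\kappa)\cat\dot p^{\,G\times h}\subseteq j_{G'}(d)$.
As $j_{G'}(d)\rest\kappa=j_G(d)$, this proves (a).

For (b), fix a condition in $\Pbb$ which decides $\dot X\cap\bigcup b$ to be some $x\in b$.
Choose $Y$ as above, containing this condition, with $Y\cap\omega_1\in f(x)$, and use a $Y$-generic filter which contains the condition.
This shows that there are stationarily many $X$ such that $G_X$ is $X$-generic, $b\in G_X$, and $\alpha_X\in f(X\cap\bigcup b)$.
Any generic $G'$ which contains this stationary set is as required, with $G=G'\cap V_\kappa$ and any $h$ containing $r$ which is generic over $V[G]$.
\end{proof}

From now on we assume the hypotheses of Theorem \ref{main}.
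Every set in $\Mcal$ is definable there from ordinals and an element of $\Gamma^\infty$, and a countable sequence of
universally Baire sets is coded by a single one.
Hence $\Mcal$ satisfies $\DC$, and $\Cbb$ adds no $\omega$-sequences to $\Mcal$.
Also $\Mcal$ satisfies AD, since universally Baire sets are determined.
The next lemma follows a standard pattern from \cite[Ch.~9]{Pmax}.

\begin{lem} \label{choice}
$\Ncal$ satisfies $\mathrm{ZFC}+\diamondsuit$ and has the same subsets of $\omega_1$ as $\Mcal[g]$.
\end{lem}

\begin{proof}
Work in $\Mcal[g]$.
The usual density argument shows that $\diamondsuit$ holds; in particular $|\Rbb|=\aleph_1$.
Let $\Theta=\Theta^{\Mcal}$.
Since $\Cbb$ is an image of $\Rbb$ in $\Mcal$, (S) implies that every function from $\omega_1$ to $\Theta$ is bounded.
For $\xi<\Theta$, the collection $\Gamma_\xi$ of sets in $\Gamma^\infty$ of Wadge rank less than $\xi$ has size at most $\aleph_1$.

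We claim that $\DC_{\omega_1}$ holds.
Every set is an image of $\gamma\times\Gamma^\infty$ for some ordinal $\gamma$, and the ordinal can always be chosen to be least.
So it suffices to consider a relation under which each countable sequence from $\Gamma^\infty$ has a successor in $\Gamma^\infty$.
For each $\xi<\Theta$ there is a least $\xi'\in(\xi,\Theta)$ such that every countable sequence from $\Gamma_\xi$ has a successor in $\Gamma_{\xi'}$.
Iterating this $\omega_1$ times, we obtain a $\xi<\Theta$ such that every countable sequence from $\Gamma_\xi$ has a successor in $\Gamma_\xi$.
Since $\Gamma_\xi$ can be well ordered, the claim follows.

By $\DC_{\omega_1}$, the poset $\Coll(\omega_2,\Pscr(\omega_1))$ adds no subsets of $\omega_1$.
It adds a well ordering of $\Pscr(\omega_1)$, hence of $\Gamma^\infty$, and so it forces the Axiom of Choice.
\end{proof}

\begin{lem} \label{capture}
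Suppose that $Z$ is universally Baire, $\psi$ is any sentence, and a poset $Q$ forces $\diamondsuit$ and
$(H(\omega_2),\in,\NS,Z)\models\psi$.
Then in $\Mcal[g]$, every $A\subseteq\omega_1$ belongs to a transitive model $H$ of $\mathrm{ZFC}^-$ of size $\aleph_1$ such that
\[
(H,\in,\NS\cap H,Z\cap H)\models\psi.
\]
\end{lem}

\begin{proof}
Let $\dot A\in\Mcal$ be a name for a subset of $\omega_1$ and let $p_0\in\Cbb$.
We will find an extension of $p_0$ which forces the conclusion for $\dot A$.
Let $Z'$ be the set of reals which code a pair $(p,\xi)$ such that $p$ forces $\xi\in\dot A$.
By (S), $Z'$ is universally Baire.

Choose $\Delta$ as in Section \ref{construction}, so large that $Q\in V_\Delta$ and that every ${<}\Delta$-universally Baire set
is universally Baire.
Let $\kappa>\Delta$ be a measurable Woodin cardinal and let $\theta>\kappa$ be inaccessible.
Choose $\pi_0:M_0\to V_\theta$ so that its range contains $p_0$, $Q$, $\Delta$, $\kappa$, and pairs of trees for $Z$ and $Z'$
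which project to complements in all extensions by posets of size $\kappa$.
By Theorem \ref{iteration}, the set of approved stacks on $M_0$ is in $\Mcal$.
Fix an $M_0$-generic $q\subseteq Q^{M_0}$, and apply Lemma \ref{guess} in $M_0[q]$ to obtain $d$ extending $p_0$.
The embeddings in a stack have critical points above $\Delta^{M_0}$, so they lift to the extensions by $q$ and fix $d$.

A \emph{state} $t$ consists of an approved stack, with last model $M_t$, and an $M_t[q]$-generic filter
$G_t\subseteq\Qbb_{<\kappa_t}^{M_t[q]}$, where $\kappa_t=\kappa^{M_t}$.
Let $j_t:M_t[q]\to N_t$ be the generic ultrapower and set
\[
p(t)=j_t(d),\qquad H_t=j_t\big((H(\omega_2),\in,\NS,Z,Z')^{M_t[q]}\big).
\]
Thus $p(t)$ is an element of $\Cbb$ of length $\kappa_t=\omega_1^{N_t}$ which extends $p_0$, and $H_t\models\psi$.
The last two predicates of $H_t$ are the true $Z\cap H_t$ and $Z'\cap H_t$.
Indeed, a real $x$ of $N_t$ is in $M_t[q][G_t]$, and so it is in the projection of one of the two trees of $M_t$ for $Z$.
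It is then in the projection of the image of that tree under $j_t$, and also under the map $\pi:M_t\to V_\theta$ of Theorem \ref{iteration}.
The same applies to $Z'$.

Write $t<t'$ if the stack of $t'$ extends that of $t$, the embedding $k:M_t\to M_{t'}$ has critical point $\kappa_t$, and $G_t\subseteq G_{t'}$.
In this case $k$ fixes each condition in the tower of $M_t[q]$, and hence
\[
k_{tt'}([f]_{G_t})=[k(f)]_{G_{t'}}
\]
defines an elementary embedding of $N_t$ into $N_{t'}$.
It maps $H_t$ to $H_{t'}$ and $p(t)$ to $p(t')$, and it fixes the ordinals below $\kappa_t$; in particular $p(t)\subseteq p(t')$.
The set of states belongs to $\Mcal$ and has the following properties.
\begin{enumerate}
\resumeenum

\item \label{limits}
An increasing chain of states of countable limit length has a limit $t$, for which $N_t$ is the direct limit of the earlier models
and $p(t)$ is the union of the earlier sequences.

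\item \label{extend}
If $p\in\Cbb$ extends $p(t)$, then there is a $t'>t$ such that $p(t')$ extends $p$.

\item \label{hit}
If $S$ is a stationary subset of $\omega_1$ in $N_t$, then there is a $t'>t$ such that $\kappa_t\in k_{tt'}(S)$ and
no term of $p(t')$ codes a state above $t$.

\saveenum
\end{enumerate}

For (\ref{limits}), take the union of the stacks, which is approved, and the union of the filters.
A maximal antichain of the tower of the limit model is the image of one from an earlier model, and it contains that antichain as a subset.
So the union of the filters is generic.

For (\ref{extend}), write $p=p(t)\cat p'$.
Extend the stack by the ultrapower by a normal measure on $\kappa_t$.
In the ultrapower $\kappa_t$ is Woodin, and there is a Woodin cardinal $\delta$ between $\kappa_t$ and its image.
Take the tree given by Fact \ref{genericity} for $\delta$, $q*G_t$, and a code for $p'$, with critical points above $\kappa_t+\omega$,
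and extend the stack along an approved branch.
Let $M$ be the last model and let $\lambda$ be the image of $\delta$.
Then $M$ and $M_t$ have the same $V_{\kappa_t+1}$, so $G_t$ is generic over $M[q]$ and the associated embedding sends $d$ to $p(t)$.
Moreover $p'\in\Cbb^{M[q][G_t][h]}$ for some generic $h\subseteq\Coll(\omega,\lambda)$.
Now Lemma \ref{steer}(a), applied in $M[q]$ to $\kappa_t<\lambda<\kappa^M$, provides $G_{t'}$.

For (\ref{hit}), extend the stack only by the ultrapower by a normal measure on $\kappa_t$, and apply Lemma \ref{steer}(b).
Then $N_{t'}$ has the same ordinal height as $M_t$, so none of its reals codes a state above $t$.

Fix a state $t_0$ and suppose that $g$ extends $p(t_0)$.
In $\Mcal[g]$ define a chain of states $t_\xi$ $(\xi<\omega_1)$ with $p(t_\xi)\subseteq g$ as follows.
At limits use (\ref{limits}).
Let $t_{\xi+1}$ be given by the first term of $g$ which codes a state $t'>t_\xi$ with $p(t')\subseteq g$.
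There is such a term by (\ref{extend}) and genericity.
Let $H$ be the direct limit of the structures $H_{t_\xi}$.
It is well founded since the chain has length $\omega_1$, and we identify it with its transitive collapse.
It has size $\aleph_1$, satisfies $\psi$, and has $g$ as an element.
In particular it contains every real, and its last two predicates are $Z$ and $Z'$.
Since $H$ satisfies $\mathrm{ZFC}^-$ with its predicates, it contains
\[
\dot A^g=\{\xi<\omega_1 : \textrm{some } (g\rest\alpha,\xi)\textrm{ has a code in }Z'\}.
\]

It remains to show that each $S$ which is stationary in $H$ is stationary in $\Mcal[g]$.
Suppose that $p^0$ extends $p(t_0)$ and forces that a state $t^0$ is on the chain, that $\dot S$ is the image in $H$
of a given stationary set of $N_{t^0}$, and that $\dot C$ is a club.
Using $\DC$ in $\Mcal$, choose increasing conditions $p^n$ and increasing states $t^n$ such that
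$\lh(p^n)<\kappa_{t^{n+1}}\leq\lh(p^{n+1})$ and $p^{n+1}$ forces that $t^{n+1}$ is on the chain and that $\dot C$ meets
the interval $(\lh(p^n),\lh(p^{n+1}))$.
Let $t$ be the limit of the $t^n$.
Then $p(t)=\bigcup_n p^n$, and this condition forces that $t$ is on the chain and that $\kappa_t\in\dot C$.
Let $t'$ be given by (\ref{hit}) for the image of our stationary set in $N_t$, and let $x$ code $t'$.
The condition $p(t')\cat\langle x\rangle$ forces that $t'$ is the successor of $t$ on the chain.
Hence it forces $\kappa_t\in\dot S\cap\dot C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion is part of Lemma \ref{choice}.
Let $\psi$ be $\forall x\exists y\,\phi(x,y)$, where $\phi$ has only bounded quantifiers, and let $x\in H(\omega_2)^{\Ncal}$.
Then $x$ is coded by some $A\subseteq\omega_1$, which is in $\Mcal[g]$.
Let $H$ be given by Lemma \ref{capture}.
It contains $x$, and therefore it contains a $y$ such that $\phi(x,y)$ holds in $(H,\in,\NS\cap H,Z\cap H)$.
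Since $\Ncal$ and $\Mcal[g]$ have the same subsets of $\omega_1$, this is a transitive substructure of
$(H(\omega_2),\in,\NS,Z)^{\Ncal}$.
So $\phi(x,y)$ holds there as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{compact}]
Let $\kappa$ be supercompact and $\lambda=2^{2^\kappa}$.
The hypotheses of Theorem \ref{main} hold after forcing with $\Coll(\omega,\lambda)$.
So it suffices to check that if $V[q]$ satisfies $\diamondsuit$ and $\psi$, then these can also be forced after collapsing $\lambda$.
This is Woodin's resurrection argument.
Force over $V[q]$ with the full stationary tower at a large Woodin cardinal $\delta$, below a condition which makes $V_{\lambda+1}$ countable.
The generic ultrapower is closed under sequences of length less than $\delta$, and $\delta$ is fixed \cite{tower}.
Hence the extension has the same $H(\omega_2)$ as the ultrapower, and it satisfies $\diamondsuit$ and $\psi$.
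It contains a $V$-generic $h\subseteq\Coll(\omega,\lambda)$ and is a forcing extension of $V[h]$.
Since $\Coll(\omega,\lambda)$ is homogeneous, this is sufficient.
\end{proof}

We close by returning to Steel's question.
Read in the contrapositive, Theorem \ref{main} says that each $\Sigma_2$-sentence which is true in $H(\omega_2)^{\Ncal}$
holds in every forcing extension satisfying $\diamondsuit$.
A positive answer would therefore follow if every $\Sigma^2_2$-sentence which can be forced together with CH
could be shown to hold in the one model $\Ncal$.

\end{document}
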